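\documentclass[a4paper,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\ensuremath{\mathcal{A}}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\setm}{\setminus}
\newcommand{\loc}{_{\rm loc}}
\newcommand{\Cpmu}{C_{p,\mu}}
\newcommand{\Hp}{H^{1,p}}
\newcommand{\Hmu}{\mathcal{H}^p_\mu}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

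\begin{document}

\title{Removable singularities for unbounded \A-(super)harmonic functions
and for equations with absorption on weighted $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
Serrin gave a sufficient condition in 1964 for a set to be removable for
$p$-harmonic functions in $L^q$. We find the necessary and sufficient
condition: for $1<p<n$ and $q>p-1$, it is the vanishing of the Bessel capacity
$B_{p,q/(q-p+1)}$. The same capacity is shown to characterize the removable
sets for $-\Delta_pu+|u|^{q-1}u=0$, and the measures $\nu$ for which
$-\Delta_pu+|u|^{q-1}u=\nu$ is solvable. This extends the Baras--Pierre
theorem from the Laplacian to the $p$-Laplacian. We also show that the
removable sets for $p$-harmonic functions in BMO are those of zero
$(n-p)$-dimensional Hausdorff measure. The removability theorems are
proved for \A-harmonic equations on $\R^n$ with a $p$-admissible weight.
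They rest on the fact that a nonremovable singularity, whatever its sign,
produces a positive measure whose growth is controlled by the mean
oscillation of the solution.}

\medskip
\noindent{\small \emph{Key words and phrases}:
absorption, \A-harmonic function, \A-superharmonic function, Bessel capacity,
BMO, measure data, $p$-admissible weight, removable singularity,
Wolff potential.}

\medskip
\noindent{\small Mathematics Subject Classification (2020):
Primary: 31C45. Secondary: 31C15, 35B60, 35J92.}

\section{Introduction}

In removability theorems, boundedness can be weakened to integrability if the
singular set is made smaller. The basic nonlinear result of this kind is due
to Serrin~\cite[Theorem~10]{Serrin}:

\begin{thm}\label{thm-Serrin}
Let $\Om\subset\R^n$ be open, $E\subset\Om$ be compact, $1<p<n$ and $q>p-1$.
If the Sobolev capacity $C_t(E)=0$ for some $t>pq/(q-p+1)$, then every
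\A-harmonic function in $L^q(\Om\setm E)$ extends to an \A-harmonic function
in $\Om$.
\end{thm}

By an \emph{\A-harmonic function} we mean a continuous weak solution of
\[
   \Div\A(x,\nabla u)=0,
\]
with $\A$ as in Heinonen--Kilpel\"ainen--Martio~\cite[(3.3)--(3.7)]{HKM}.
The model case is the $p$-Laplacian
$\Delta_pu=\Div(|\nabla u|^{p-2}\nabla u)$.

For $q=\infty$ the picture is complete. Sets of zero $p$-capacity are
removable, and Bj\"orn~\cite{Bj} showed that on weighted $\R^n$, $n\ge2$,
there are no other removable sets, apart from an explicit exceptional case
which does not occur for bounded $\Om$. See Bj\"orn--Bj\"orn~\cite{BBlocal}
for metric spaces. For finite $q$, however, Theorem~\ref{thm-Serrin} says
nothing about sets of the critical dimension $n-pq/(q-p+1)$, and one is led
to ask: \emph{Exactly which sets are removable for \A-harmonic functions in
$L^q$?}

For the Laplacian the answer is classical. It is the vanishing of the Bessel
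capacity $B_{2,q/(q-1)}$, see Littman~\cite{Littman} and
Adams--Hedberg~\cite[Chapters~2 and~3]{AH}. The proof moves both derivatives
onto a test function, which cannot be done when $p\ne2$.
\emph{Nonnegative} \A-harmonic functions extend superharmonically across sets
of zero $p$-capacity. For them the answer therefore follows from the potential
estimates of Kilpel\"ainen--Mal\'y~\cite{KM}, as in
Phuc--Verbitsky~\cite{PV}, where the capacity $B_{p,q/(q-p+1)}$ is shown to
govern the equation $-\Delta_pu=u^q$. A function that changes sign need not
have a Riesz measure on $E$. To our knowledge, only sufficient conditions have
been available for such functions, such as Theorem~\ref{thm-Serrin} and those
in Koskela--Martio~\cite{KoMa}.

From now on $n\ge2$, $\Om\subset\R^n$ is bounded, nonempty and open, and
$E\subset\Om$ is a relatively closed set containing no component of $\Om$.
We say that $E$ is \emph{removable} for a class of \A-(super)harmonic functions
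in $\Om\setm E$ if every function in the class has an \A-(super)harmonic
extension to $\Om$. On unweighted $\R^n$ we answer the question as follows.

\begin{thm}\label{thm-unweighted}
Let $\R^n$ be unweighted, $1<p<n$ and $q>p-1$. Then $E$ is removable for
\A-harmonic functions in $L^q(\Om\setm E)$ if and only if
\[
   B_{p,q/(q-p+1)}(E)=0.
\]
\end{thm}

Next, equip $\R^n$ with $d\mu=w\,dx$, where $w$ is a $p$-admissible weight and
$1<p<\infty$. The Bessel capacity is then replaced by a condition on the Wolff
potentials
\[
  W^\nu(x,R)=\int_0^R
  \biggl(\frac{r^p\nu(B(x,r))}{\mu(B(x,r))}\biggr)^{1/(p-1)}\frac{dr}{r}.
\]
We call a Borel set \emph{$q$-null} if it does not contain the support of any
compactly supported measure $\nu\ge0$, $\nu\ne0$, with
$W^\nu(\,\cdot\,,1)\in L^q(\R^n,\mu)$.

\begin{thm}\label{thm-Lq}
Let $q>p-1$. On weighted $\R^n$ the following are equivalent\/\textup{:}
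\begin{enumerate}
\item\label{q-h} $E$ is removable for \A-harmonic functions in
$L^q(\Om\setm E,\mu)$\textup{;}
\item\label{q-s} $E$ is removable for \A-superharmonic functions in
$L^q(\Om\setm E,\mu)$\textup{;}
\item\label{q-n} $E$ is $q$-null.
\end{enumerate}
\end{thm}

In particular, the removable sets do not depend on $\A$. They are, however, not
the same as those for quasiharmonic functions, in contrast to the bounded case
in \cite{Bj}; see Example~\ref{ex-quasi}.

Between $L^q$ and $L^\infty$ lies BMO. Here the right gauge is the Hausdorff
measure of codimension $p$,
\[
  \Hmu(E)=\lim_{\delta\to0}\inf\biggl\{\sum_i\frac{\mu(B(x_i,r_i))}{r_i^p}:
   E\subset\bigcup_iB(x_i,r_i),\ r_i\le\delta\biggr\}.
\]
On unweighted $\R^n$ with $p\le n$, it is comparable to the
$(n-p)$-dimensional Hausdorff measure.

\begin{thm}\label{thm-BMO}
On weighted $\R^n$ the following are equivalent\/\textup{:}
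\begin{enumerate}
\item\label{b-h} $E$ is removable for functions in $\BMO(\Om,\mu)$ which are
\A-harmonic in $\Om\setm E$\textup{;}
\item\label{b-s} $E$ is removable for functions in $\BMO(\Om,\mu)$ which are
\A-superharmonic in $\Om\setm E$\textup{;}
\item\label{b-n} $\Hmu(E)=0$.
\end{enumerate}
\end{thm}

This is a nonlinear counterpart of Kaufman's theorem~\cite{Kaufman} for
analytic functions. The preceding results all come from one principle, which
does not refer to any particular function space. Let
\[
  \osc_\gamma(u,B)=\inf_{c\in\R}
  \biggl(\frac{1}{\mu(B)}\int_B|u-c|^\gamma\,d\mu\biggr)^{1/\gamma}.
\]

\begin{thm}\label{thm-measure}
Assume that $\Cpmu(E)=0$ and $\gamma>p-1$. Let $u\in L^\gamma\loc(\Om,\mu)$ be
\A-(super)harmonic in $\Om\setm E$, with no \A-(super)harmonic extension to
$\Om$. Then there are $\delta>0$ and a measure $\nu\ge0$, $\nu\ne0$, with
compact support in $E$, such that
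\begin{equation}\label{eq-growth}
   \nu(B)\le\frac{\mu(B)}{r^p}\osc_\gamma(u,2B)^{p-1}
\end{equation}
for all balls $B$ of radius $r\le\delta$ that meet $\supp\nu$.
\end{thm}

The closest earlier results that we know of are due to
Kilpel\"ainen--Zhong~\cite{KZ} and M\"ak\"al\"ainen~\cite{Mak}. They
characterized the removable sets for H\"older continuous solutions by
estimating the Riesz measure of the solution of an obstacle problem. That
argument uses the continuity of $u$ across $E$.

Our method also applies to the equation with absorption
\begin{equation}\label{eq-abs}
   -\Div\A(x,\nabla u)+w|u|^{q-1}u=0,
\end{equation}
where no growth condition near $E$ is imposed. By a \emph{solution} of
\eqref{eq-abs} we mean a locally bounded weak solution. For the Laplacian,
Baras--Pierre~\cite{BP} proved that $B_{2,q/(q-1)}$ characterizes both the
removable sets and the admissible measure data. For the $p$-Laplacian, isolated
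singularities were treated by V\'azquez--V\'eron~\cite{VV}.
Bidaut-V\'eron~\cite{BV} showed that sets satisfying Serrin's condition are
removable and are not charged by admissible data. In the other direction,
Bidaut-V\'eron--Nguyen--V\'eron~\cite{BNV} solved the Dirichlet problem for all
data that do not charge sets of zero $B_{p,q/(q-p+1)}$-capacity. The next two
theorems close the gap between these results, which as far as we know has
remained open.

\begin{thm}\label{thm-abs}
Let $q>p-1$ and $\mu(E)=0$. Then every solution of \eqref{eq-abs} in
$\Om\setm E$ is a solution in $\Om$ if and only if $E$ is $q$-null.
On unweighted $\R^n$ with $p<n$, this means that $B_{p,q/(q-p+1)}(E)=0$.
\end{thm}

\begin{thm}\label{thm-good}
Let $\Om$ be a bounded domain in unweighted $\R^n$, $1<p<n$ and $q>p-1$.
Let $\nu$ be a finite signed Radon measure on $\Om$. Then
\[
   -\Delta_pu+|u|^{q-1}u=\nu\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
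\]
has a renormalized solution if and only if $|\nu|(F)=0$ for every Borel set
$F\subset\Om$ with $B_{p,q/(q-p+1)}(F)=0$.
\end{thm}

The ``if'' part of Theorem~\ref{thm-good} is the result of \cite{BNV} just
mentioned. The constructions of nonremovable singularities below use known
potential estimates. Our contribution lies in the opposite implications.

The key to these is Lemma~\ref{lem-flux}. It bounds the flux of $u$ through a
covering of $E$ by a sum of mean oscillations, as
Harvey--Polking~\cite{HP} did for linear equations. For a nonlinear equation,
the energy estimate in one covering ball involves the unknown flux through all
the other balls. We choose the cutoff function so that these errors add up to a
small multiple of the total flux, and can be absorbed. The bounded test
functions that we use are of a type familiar from
Boccardo--Gallou\"et~\cite{BG} and \cite{KM}. The passage from coverings to
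measures follows Howroyd's proof of Frostman's lemma, see
Mattila~\cite[Chapter~8]{Mattila}.

\section{Notation and preliminaries}\label{sect-prelim}

\emph{In the rest of the paper, $n\ge2$, $1<p<\infty$ and $d\mu=w\,dx$ for a
$p$-admissible weight $w$. The sets $\Om$ and $E$ are as in the introduction,
and $\A$ satisfies\/ \textup{(3.3)--(3.7)} in\/ \textup{\cite{HKM}}. We fix
$q>p-1$ and write $s=q/(p-1)$ and $s'=q/(q-p+1)$.}

\medskip

Our notation is that of \cite{HKM}. Thus $\A(x,\cdot)$ is continuous, strictly
monotone, odd and homogeneous of degree $p-1$, and
\[
   \A(x,\xi)\cdot\xi\ge\alpha w(x)|\xi|^p,\qquad
   |\A(x,\xi)|\le\beta w(x)|\xi|^{p-1}.
\]
We abbreviate $\A(x,\nabla u)$ to $\A(\nabla u)$. Lebesgue and Sobolev spaces
are taken with respect to $\mu$. The measure $\mu$ is doubling, so the
noncentred maximal operator $M$ associated with $\mu$ is bounded on $L^t$ for
$t>1$. The Sobolev inequality gives $\Hp\loc\subset L^{\kappa p}\loc$ for some
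$\kappa>1$.

Balls are open, and measures are nonnegative Radon measures unless they are
called signed. If all truncations of $u$ belong to $\Hp\loc$, then $\nabla u$
is the limit of their gradients. A function on $\Om\setm E$ is \emph{locally
bounded in $\Om$} if it is essentially bounded on $K\setm E$ for every compact
$K\subset\Om$. The letter $C$ denotes constants which may change from line to
line.

If $\Cpmu(E)=0$, then $\mu(E)=0$ and
\begin{equation}\label{eq-Sob-rem}
   \Hp(G\setm E)=\Hp(G)\quad\text{for open }G\subset\Om,
\end{equation}
see \cite[Chapter~2]{HKM}. We also need the results for bounded functions.

\begin{thm}\label{thm-bounded}
\begin{enumerate}
\item\label{bd-zero}
Assume that $\Cpmu(E)=0$. An \A-harmonic function in $\Om\setm E$ which is
locally bounded in $\Om$ has an \A-harmonic extension to $\Om$. An
\A-superharmonic function $u$ in $\Om\setm E$ such that $u_-$ is locally
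bounded in $\Om$ has an \A-superharmonic extension to $\Om$.
\item\label{bd-pos}
Assume that $\Cpmu(E)>0$. Then there is a bounded \A-harmonic function in
$\Om\setm E$ with no \A-harmonic extension to $\Om$, bounded or not. The same
is true for \A-superharmonic functions.
\end{enumerate}
\end{thm}

Part~\ref{bd-zero} is \cite[Theorems~7.35 and~7.36]{HKM}. Part~\ref{bd-pos} is
what is shown in the proofs of Theorems~1.3 and~1.5 in Bj\"orn~\cite{Bj}, since
$\Om$ is bounded.

An \A-superharmonic function $V$ has the Riesz measure
$-\Div\A(\nabla V)\ge0$, and is \A-harmonic outside its support. The next
theorem is due to Kilpel\"ainen and Mal\'y on unweighted $\R^n$, see \cite{KM},
and to Mikkonen~\cite{Mikkonen} on weighted $\R^n$. See also
\cite[Chapter~21]{HKM}.

\begin{thm}\label{thm-Wolff}
Every measure with compact support in a ball is the Riesz measure of a
nonnegative \A-superharmonic function in that ball. If $V\ge0$ is
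\A-superharmonic in $B(x,3r)$ with Riesz measure $\nu$, then
\[
   V(x)\le C\inf_{B(x,r)}V+CW^\nu(x,2r).
\]
\end{thm}

Fix a ball $B_*\supset\overline\Om$, with radius $R_*$. For a measure $\nu$
with compact support in $\Om$, let $U_\nu\ge0$ be an \A-superharmonic function
in $100B_*$ with Riesz measure $\nu$. By Theorem~\ref{thm-Wolff},
\begin{equation}\label{eq-U}
   U_\nu(x)\le C\inf_{B_*}U_\nu+CW^\nu(x,4R_*)\quad\text{for }x\in B_*.
\end{equation}

\begin{lem}\label{lem-U}
Assume that $\mu(E)=0$ and that $\nu\ne0$ has compact support in $E$. Then
$-U_\nu|_{\Om\setm E}$ is \A-harmonic and has no \A-superharmonic extension to
$\Om$.
\end{lem}

\begin{proof}
Such an extension $V$ would satisfy $\nabla V=-\nabla U_\nu$ a.e. Its Riesz
measure would then be $-\nu$, which is impossible.
\end{proof}

\section{The flux estimate}\label{sect-flux}

For a ball $B=B(y,r)$, let
\[
   \zeta_B(x)=\min\{1,(2-|x-y|/r)_+\}.
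\]
Then $\chi_B\le\zeta_B\le\chi_{2B}$ and $|\nabla\zeta_B|\le1/r$.

\begin{deff}
A \emph{weighted cover} with \emph{mesh} $\delta$ of a compact set $K$ is a
finite family of numbers $c_i>0$ and balls $B_i$, which meet $K$ and have radii
$r_i\le\delta$, such that $\sum_ic_i\chi_{B_i}\ge1$ on $K$. With it we associate
\[
   \phi=\sum_ic_i\zeta_{B_i}^p,\qquad \psi=(1-\phi)_+
   \qquad\text{and}\qquad\Lambda=\sum_ic_ir_i^{-p}\chi_{2B_i}.
\]
\end{deff}

Note that $\psi=0$ in a neighbourhood of $K$, and that $\psi(x)=1$ if
$\dist(x,K)\ge3\delta$.

Let $D$ be a ball of radius $\rho$ with $\overline{3D}\subset\Om$. Take a
weighted cover of $K=E\cap\overline{2D}$ with mesh $\rho$, and let
$\Psi=\zeta_D\psi$. This is a Lipschitz function with compact support in
$\Om\setm E$, and $0\le\Psi\le1$.

We consider functions $u$ whose truncations belong to $\Hp\loc(\Om\setm E)$ and
for which $|\nabla u|^{p-1}\in L^1\loc(\Om\setm E)$. We assume that there is a
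measure $\lambda$ on $\Om\setm E$ such that
\begin{equation}\label{eq-hyp}
  \int H'(u)\theta\,\A(\nabla u)\cdot\nabla u\,dx
  +\int H(u)\A(\nabla u)\cdot\nabla\theta\,dx\le\int\theta\,d\lambda
\end{equation}
for all Lipschitz functions $\theta\ge0$ with compact support in $\Om\setm E$
and all nondecreasing $C^1$-functions $H:\R\to[0,1]$ with bounded derivative.
An \A-subsolution in $\Om\setm E$ satisfies \eqref{eq-hyp} with $\lambda=0$.

\begin{lem}\label{lem-flux}
Let $u$ be as above, $\gamma>p-1$ and $m>p$. Define the \emph{flux}
\[
   \Phi=\int|\nabla u|^{p-1}\Psi^{m-1}\zeta_D|\nabla\psi|\,d\mu
\]
and, for balls $B$,
\[
   a(B)=\inf_{c\in\R}\biggl(\frac{1}{\mu(2B)}
        \int_{2B}|u-c|^\gamma\Psi^{m-p}\,d\mu\biggr)^{1/\gamma}.
\]
Then
\begin{equation}\label{eq-flux}
   \Phi\le C\sum_ic_i\frac{\mu(B_i)}{r_i^p}a(B_i)^{p-1}
       +C\int\phi\Psi^m\,d\lambda
\end{equation}
and
\begin{equation}\label{eq-flux2}
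   \int|\nabla u|^{p-1}|\nabla\Psi^m|\,d\mu
   \le C\biggl(\Phi+\frac{\mu(D)}{\rho^p}a(2D)^{p-1}+\int\Psi^m\,d\lambda\biggr).
\end{equation}
Here $C$ only depends on $p$, $\gamma$, $m$, $\alpha$, $\beta$ and the doubling
constant of $\mu$.
\end{lem}

It is essential that $C$ does not depend on the number of balls or on their
overlap.

\begin{proof}
Let $d\tau=|\nabla u|^{p-1}\Psi^{m-1}\zeta_D|\nabla\psi|\,d\mu$, so that $\Phi$
is the total mass of $\tau$. For a ball $B$ of radius $r\le2\rho$, let
\[
   \theta=\zeta_B^p\Psi^m\quad\text{and}\quad
   N(B)=\frac1r\int|\nabla u|^{p-1}\zeta_B^{p-1}\Psi^{m-1}\,d\mu.
\]
Both $\Phi$ and $N(B)$ are finite, as $\Psi$ has compact support in
$\Om\setm E$.

We first estimate $N(B)$, assuming that $a(B)<\infty$. Let $a>a(B)$ and choose
$c$ such that $\int_{2B}|u-c|^\gamma\Psi^{m-p}\,d\mu\le a^\gamma\mu(2B)$. Write
$\gamma=(1+\omega)(p-1)$, where $\omega>0$, and define $H$ by
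\[
   H(-\infty)=0,\qquad
   H'(t)=\frac{\omega}{2a}\biggl(1+\frac{|t-c|}{a}\biggr)^{-1-\omega}.
\]
Then $0\le H\le1$ and
\[
   \int_{2B}H'(u)^{1-p}\Psi^{m-p}\,d\mu\le Ca^{p-1}\mu(B).
\]
For $\eps>0$, Young's inequality gives
\[
   \frac1r|\nabla u|^{p-1}\zeta_B^{p-1}\Psi^{m-1}
   \le\eps H'(u)|\nabla u|^p\theta
     +\frac{\eps^{1-p}}{r^p}H'(u)^{1-p}\Psi^{m-p}\chi_{2B},
\]
and thus
\begin{equation}\label{eq-N1}
   N(B)\le\eps\int H'(u)|\nabla u|^p\theta\,d\mu
       +C\eps^{1-p}\frac{\mu(B)}{r^p}a^{p-1}.
\end{equation}
As $|\nabla\zeta_D|\le2/r$, we have
\[
   |\nabla\theta|\le\frac{p+2m}{r}\zeta_B^{p-1}\Psi^{m-1}
      +m\zeta_B^p\Psi^{m-1}\zeta_D|\nabla\psi|.
\]
Hence, by \eqref{eq-hyp},
\[
   \int H'(u)|\nabla u|^p\theta\,d\mu
   \le C\biggl(N(B)+\int\zeta_B^p\,d\tau+\int\zeta_B^p\Psi^m\,d\lambda\biggr).
\]
Insert this into \eqref{eq-N1}, absorb $N(B)$ and let $a\to a(B)$. For all
sufficiently small $\eps$ we obtain
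\begin{equation}\label{eq-N2}
   N(B)\le C\eps\biggl(\int\zeta_B^p\,d\tau+\int\zeta_B^p\Psi^m\,d\lambda\biggr)
      +C\eps^{1-p}\frac{\mu(B)}{r^p}a(B)^{p-1}.
\end{equation}

We now sum over the cover. Since
$|\nabla\psi|\le p\sum_ic_i\zeta_{B_i}^{p-1}/r_i$, it follows from
\eqref{eq-N2} that
\[
   \Phi\le p\sum_ic_iN(B_i)
   \le C\eps\biggl(\int\phi\,d\tau+\int\phi\Psi^m\,d\lambda\biggr)
     +C\eps^{1-p}\sum_ic_i\frac{\mu(B_i)}{r_i^p}a(B_i)^{p-1}.
\]
The measure $\tau$ is concentrated on the set where $\Psi>0$, and there
$\phi<1$. Thus $\int\phi\,d\tau\le\Phi$. Choosing $\eps$ small gives
\eqref{eq-flux}.

Finally, $\zeta_{2D}=1$ on $\supp\Psi$, so the left-hand side of
\eqref{eq-flux2} is at most $m\Phi+2mN(2D)$. Hence \eqref{eq-flux2} follows
from \eqref{eq-N2} with $B=2D$.
\end{proof}

\section{From singularities to measures;
Theorem~\ref{thm-measure}}\label{sect-measure}

\emph{In this section we add the assumptions $\Cpmu(E)=0$ and $\gamma>p-1$ to
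those from Section~\ref{sect-prelim}.}

\medskip

Theorem~\ref{thm-measure} is deduced from the following result for
subsolutions.

\begin{prop}\label{prop-sub}
Let $v\ge1$ be a locally bounded \A-subsolution in $\Om\setm E$ such that
$v\in L^\gamma\loc(\Om)$. If $v$ is not locally bounded in $\Om$, then there
are $\delta>0$ and a measure $\nu\ne0$, with compact support in $E$, such that
\eqref{eq-growth} holds with $u=v$ for all balls of radius at most $\delta$ that
meet $\supp\nu$.
\end{prop}

\begin{proof}
There is $x_0\in E$ such that $v$ is unbounded in every neighbourhood of $x_0$.
Let $D=B(x_0,\rho)$, where $\overline{3D}\subset\Om$, and let
$K=E\cap\overline{2D}$. If a ball $B$ of radius $r\le\rho/4$ meets $K$, then
$2B\subset3D$, and we let
\[
   h(B)=r^{-p}\mu(B)\osc_\gamma(v,2B)^{p-1}<\infty.
\]
For $0<\delta\le\rho/4$ and $f\in C(K)$, let
\[
   P_\delta(f)=\inf\Bigl\{\sum_ic_ih(B_i):\sum_ic_i\chi_{B_i}\ge f
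   \text{ on }K\Bigr\}.
\]
The sums are finite, $c_i>0$, and the balls meet $K$ and have radii at most
$\delta$. The functional $P_\delta$ is sublinear. We distinguish two cases.

\medskip
\emph{Case}~1. \emph{$P_\delta(1)>0$ for some $\delta$.}

By the Hahn--Banach theorem, there is a linear functional $L\le P_\delta$ on
$C(K)$ with $L(1)=P_\delta(1)$. Since $P_\delta(f)=0$ for $f\le0$, it is
positive, and is thus given by a measure $\nu\ne0$ on $K$. Let $B$ be one of
the admissible balls. Then $L(f)\le h(B)$ whenever $f\le\chi_B$ on $K$. Hence
$\nu(B)\le h(B)$, as required.

\medskip
\emph{Case}~2. \emph{$P_\delta(1)=0$ for all $\delta$.}

We shall show that $v$ is bounded near $x_0$, so that this case cannot occur.
There is a sequence of weighted covers of $K$, with meshes tending to $0$,
along which $\sum_ic_ih(B_i)\to0$. Let $\psi_k$ be their cutoff functions and
$\Phi_k$ be the fluxes of $v$, with $m=2p$. Then $\psi_k\to1$ outside $K$.
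Since $a(B_i)\le\osc_\gamma(v,2B_i)$, Lemma~\ref{lem-flux} shows that
\begin{equation}\label{eq-noflux}
   \int_D|\nabla v|^{p-1}|\nabla\psi_k^m|\,d\mu\le m\Phi_k\to0.
\end{equation}

Assume that $v\in L^t\loc(D)$ for some $t\ge\gamma$. Let $b=t-p+1>0$ and
$\gamma=(1+\omega)(p-1)$. For $l>1$ and $y>0$, let
\[
   H_l(y)=\int_0^y\min\{z^{b-1},l^{b+\omega}z^{-1-\omega}\}\,dz.
\]
Then $H_l(y)\le C\min\{y,l\}^b$. Therefore $H_l(y)^pH_l'(y)^{1-p}$ is at most
$Cy^t$ for $y\le l$, and at most $Cl^{t-\gamma}y^\gamma\le Cy^t$ for $y>l$.
Here $C$ is independent of $l$.

Let $0\le\theta\in C_0^\infty(D)$ and use $H_l(v)\theta^p\psi_k^m$ as a test
function. After applying Young's inequality to the term containing
$\nabla\theta$, we get
\[
   \int H_l'(v)|\nabla v|^p\theta^p\psi_k^m\,d\mu
   \le C\int v^t|\nabla\theta|^p\,d\mu+Cl^b\|\theta\|_\infty^p\Phi_k.
\]
Letting first $k\to\infty$ and then $l\to\infty$ yields
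\begin{equation}\label{eq-Cacc}
   \int_{D\setm E}v^{t-p}|\nabla v|^p\theta^p\,d\mu
   \le C\int v^t|\nabla\theta|^p\,d\mu.
\end{equation}
By \eqref{eq-Sob-rem}, $v^{t/p}\in\Hp\loc(D)$, and so
$v\in L^{\kappa t}\loc(D)$.

Starting from $t=\gamma$, we reach an exponent $t\ge p$ after finitely many
steps. As $v\ge1$, it then follows from \eqref{eq-Cacc} and \eqref{eq-Sob-rem}
that $v\in\Hp\loc(D)$. Testing with $\theta\psi_k^m$ and using
\eqref{eq-noflux} gives $\int\A(\nabla v)\cdot\nabla\theta\,dx\le0$. Thus $v$ is
an \A-subsolution in all of $D$, and is therefore locally bounded in $D$, see
\cite[Chapter~3]{HKM}. This contradicts the choice of $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-measure}]
Let first $u$ be \A-superharmonic in $\Om\setm E$. Then $v=1+u_-$ is a locally
bounded \A-subsolution there. By Theorem~\ref{thm-bounded}\,\ref{bd-zero}, it
is not locally bounded in $\Om$. Since $v$ is a $1$-Lipschitz function of $u$,
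we have $\osc_\gamma(v,2B)\le\osc_\gamma(u,2B)$, and
Proposition~\ref{prop-sub} provides the measure.

If $u$ is \A-harmonic, then at least one of $1+u_-$ and $1+u_+$ is not locally
bounded in $\Om$, and we argue in the same way.
\end{proof}

\section{Functions in \texorpdfstring{$L^q$}{Lq};
Theorems~\ref{thm-unweighted} and~\ref{thm-Lq}}\label{sect-Lq}

The growth condition \eqref{eq-growth} controls the fractional maximal function
\[
   S^\nu(x,R)=\sup_{0<r\le R}
   \biggl(\frac{r^p\nu(B(x,r))}{\mu(B(x,r))}\biggr)^{1/(p-1)}.
\]
To pass to the Wolff potential we use a weighted form of the
Muckenhoupt--Wheeden inequality~\cite{MW}. We include the short proof, which
follows theirs.

\begin{lem}\label{lem-MW}
Let $\nu$ be a measure with compact support, $R>0$ and $0<t<\infty$. Then
\[
   \int W^\nu(x,R)^t\,d\mu(x)\le C\int S^\nu(x,6\sqrt n\,R)^t\,d\mu(x),
\]
where $C$ is independent of $\nu$ and $R$.
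\end{lem}

\begin{proof}
Consider the dyadic cubes $Q$ with side length $\ell(Q)<2R$, and let
\[
   a_Q=\biggl(\frac{\ell(Q)^p\nu(3Q)}{\mu(Q)}\biggr)^{1/(p-1)},\qquad
   f=\sum_Qa_Q\chi_Q,\qquad f^*=\sup_Qa_Q\chi_Q.
\]
By the doubling property, $W^\nu(\,\cdot\,,R)\le Cf$ and
$f^*\le CS^\nu(\,\cdot\,,6\sqrt n\,R)$. It thus suffices to show that
$\|f\|_t\le C\|f^*\|_t$. By monotone convergence, we may keep only finitely
many generations of cubes, so that $\|f\|_t<\infty$.

Fix a cube $Q_0$, and let $f_k$ be the sum of $a_Q\chi_Q$ over all
$Q\subset Q_0$ with $\ell(Q)=2^{-k}\ell(Q_0)$. Then
\[
   \int_{Q_0}f_k^{p-1}\,d\mu\le3^n2^{-kp}a_{Q_0}^{p-1}\mu(Q_0).
\]
With $b=\min\{1,p-1\}$, H\"older's inequality gives
\begin{equation}\label{eq-Carleson}
   \int_{Q_0}\Bigl(\sum_{k\ge0}f_k\Bigr)^b\,d\mu
   \le\sum_{k\ge0}\int_{Q_0}f_k^b\,d\mu\le Ca_{Q_0}^b\mu(Q_0).
\end{equation}

For $l>0$, the set $\{f>l\}$ is the disjoint union of the maximal cubes $Q_0$
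with $\sum_{Q\supset Q_0}a_Q>l$. On such a cube, $f\le l+\sum_kf_k$. If
$f^*\le\eps l$ somewhere in $Q_0$, then $a_{Q_0}\le\eps l$. Hence, by
\eqref{eq-Carleson} and Chebyshev's inequality,
\[
   \mu(\{f>2l\})\le C\eps^b\mu(\{f>l\})+\mu(\{f^*>\eps l\}).
\]
Integrate against $l^{t-1}\,dl$ and choose $\eps$ small.
\end{proof}

If $\nu$ has compact support, then changing $R$ alters $W^\nu(\,\cdot\,,R)$ and
$S^\nu(\,\cdot\,,R)$ only by bounded functions with bounded support. Also,
$S^\nu(x,R)\le CW^\nu(x,2R)$. Therefore
\begin{equation}\label{eq-WS}
   W^\nu(\,\cdot\,,R)\in L^q\quad\Longleftrightarrow\quad
   S^\nu(\,\cdot\,,R')\in L^q
\end{equation}
for any $R,R'>0$. We shall use this in the following form.

\begin{lem}\label{lem-G}
Let $\nu$ be a measure with compact support in a $q$-null set. Assume that there
are $\delta>0$ and $0\le G\in L^s(\R^n)$ such that
\[
   \nu(B)\le\frac1{r^p}\int_{2B}G\,d\mu
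\]
for all balls $B$ of radius $r\le\delta$ that meet $\supp\nu$. Then $\nu=0$.
\end{lem}

\begin{proof}
We have $S^\nu(\,\cdot\,,\delta)^{p-1}\le CMG\in L^s$. Thus
$W^\nu(\,\cdot\,,1)\in L^q$, by \eqref{eq-WS}.
\end{proof}

\begin{lem}\label{lem-cover}
Let $K$ be a compact $q$-null set and $\delta>0$. Then $K$ has weighted covers
with mesh $\delta$ for which $\|\Lambda\|_{s'}$ is arbitrarily small. Moreover,
$\Cpmu(K)=0$.
\end{lem}

\begin{proof}
For $f\in C(K)$ and $g\in L^{s'}(\R^n)$, let
\[
   P(f,g)=\inf\biggl\{\Bigl\|\Bigl(g+\sum_ic_ir_i^{-p}\chi_{2B_i}\Bigr)_+\Bigr\|_{s'}:
   \sum_ic_i\chi_{B_i}\ge f\text{ on }K\biggr\}.
\]
As before, the sums are finite, $c_i>0$, and the balls meet $K$ and have radii
$r_i\le\delta$. Since $P$ is sublinear, there is a linear functional $L\le P$
with $L(1,0)=P(1,0)$. For $f\le0$ we have $P(f,g)\le\|g_+\|_{s'}$. It follows
that
\[
   L(f,g)=\int f\,d\nu+\int gG\,d\mu
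\]
for some measure $\nu$ on $K$ and some $0\le G\in L^s$.

Let $B$ be an admissible ball of radius $r$. If $f\le\chi_B$ on $K$, then
$P(f,-r^{-p}\chi_{2B})=0$. Thus $\nu(B)\le r^{-p}\int_{2B}G\,d\mu$.
Lemma~\ref{lem-G} shows that $P(1,0)=\nu(K)=0$, which is the first claim.

For the second claim, take $\delta=1$. Then $\phi\le\Lambda$, and
$|\nabla\phi|^p\le p^p\phi^{p-1}\Lambda$ by H\"older's inequality. The function
$\min\{\phi,1\}$ equals $1$ near $K$. Hence
$\Cpmu(K)\le C\int\Lambda\,d\mu\le C\|\Lambda\|_{s'}$, with $C$ depending on $K$
but not on the cover.
\end{proof}

\begin{prop}\label{prop-Lq}
Assume that $E$ is $q$-null. Then $\Cpmu(E)=0$. If $v\ge1$ is a locally bounded
\A-subsolution in $\Om\setm E$ and $v\in L^q\loc(\Om)$, then $v$ is locally
bounded in $\Om$.
\end{prop}

\begin{proof}
As $E$ is a countable union of compact sets, $\Cpmu(E)=0$ by
Lemma~\ref{lem-cover}. Assume that $v$ is not locally bounded in $\Om$. Fix
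$p-1<\gamma<q$, and let $\nu\ne0$ and $\delta$ be given by
Proposition~\ref{prop-sub}. After decreasing $\delta$, we may assume that all
the relevant balls $2B$ lie in a compact set $K'\subset\Om$. The function
\[
   G=M(v^\gamma\chi_{K'})^{(p-1)/\gamma}
\]
belongs to $L^s$, because $q/\gamma>1$. Moreover,
$\osc_\gamma(v,2B)^{p-1}\le G$ on $2B$. Thus \eqref{eq-growth} and
Lemma~\ref{lem-G} show that $\nu=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Lq}]
Assume that \ref{q-n} holds, and let $u\in L^q(\Om\setm E)$ be
\A-superharmonic. By Proposition~\ref{prop-Lq}, $\Cpmu(E)=0$ and $1+u_-$ is
locally bounded in $\Om$. If $u$ is \A-harmonic, then so is $-u$, and $1+u_+$ is
locally bounded in $\Om$ as well. Now \ref{q-h} and \ref{q-s} follow from
Theorem~\ref{thm-bounded}\,\ref{bd-zero}.

Assume instead that \ref{q-n} fails. If $\Cpmu(E)>0$, then \ref{q-h} and
\ref{q-s} fail by Theorem~\ref{thm-bounded}\,\ref{bd-pos}. Otherwise
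$\mu(E)=0$. Let $\nu\ne0$ have compact support in $E$ and satisfy
$W^\nu(\,\cdot\,,1)\in L^q$. Then $U_\nu\in L^q(B_*)$ by \eqref{eq-U}, and
Lemma~\ref{lem-U} shows that \ref{q-h} and \ref{q-s} fail.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-unweighted}]
Let $\mathcal{G}_p$ be the Bessel kernel of order $p$. A compact set $K$ has
$B_{p,s'}(K)>0$ if and only if it carries a measure $\nu\ne0$ with
$\mathcal{G}_p*\nu\in L^s$, see \cite[Theorem~2.2.7]{AH}. For $p<n$, the
$L^s$-norms of $\mathcal{G}_p*\nu$ and of
$\sup_{0<r\le1}r^{p-n}\nu(B(\,\cdot\,,r))$ are comparable, see
\cite[Theorem~3.6.2]{AH}. The latter function is a constant multiple of
$S^\nu(\,\cdot\,,1)^{p-1}$. By \eqref{eq-WS}, we conclude that
\begin{equation}\label{eq-Bessel}
   K\text{ is $q$-null}\quad\Longleftrightarrow\quad B_{p,s'}(K)=0.
\end{equation}
By countable subadditivity the same is true for $E$, and Theorem~\ref{thm-Lq}
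applies.
\end{proof}

\begin{example}\label{ex-quasi}
Let $\Om=B(0,1)$ in unweighted $\R^n$, $E=\{0\}$, $1<p<n$ and
$q=n(p-1)/(n-p)$. Then $ps'=n$, so $B_{p,s'}(E)=0$ and $E$ is removable for
\A-harmonic functions in $L^q$.

Now let $Q>1$. By Bj\"orn--Bj\"orn~\cite[Theorem~5.1]{BBpower}, $|x|^{-b}$ is
$Q$-quasiharmonic in $\Om\setm E$ if $b<(n-p)/(p-1)$ is close enough to
$(n-p)/(p-1)$. This function belongs to $L^q(\Om)$ and is unbounded near $0$.
So $E$ is not removable for $Q$-quasiharmonic functions in $L^q$. We do not
characterize the removable sets for that class.
\end{example}

\section{Functions in BMO; Theorem~\ref{thm-BMO}}\label{sect-BMO}

We say that $u\in\BMO(\Om,\mu)$ if $u\in L^1\loc(\Om)$ and $\osc_1(u,B)$ is
bounded over all balls $B\Subset\Om$. On unweighted $\R^n$, results like the
next lemma are known, cf.\ Mingione~\cite{Mingione}. We deduce it from
Theorem~\ref{thm-Wolff}.

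\begin{lem}\label{lem-BMO}
Let $\nu$ be a measure with compact support in $\Om$. If
$S^\nu(\,\cdot\,,\delta)$ is bounded for some $\delta>0$, then
$U_\nu\in\BMO(\Om,\mu)$.
\end{lem}

\begin{proof}
Note that $S^\nu(\,\cdot\,,R)$ is bounded for every $R$. Write $U=U_\nu$ and fix
$x\in\Om$. The constants below may depend on $\nu$ and $U$, but not on $x$. Let
\[
   r_j=16\cdot8^{-j}R_*,\quad B_j=B(x,r_j),\quad m_j=\inf_{B_j}U
   \quad\text{and}\quad d_j=m_j-m_{j-1}\ge0.
\]
Since $B_1\supset B_*$, we have $d_1\le\inf_{B_*}U<\infty$.

If $y\in B_j$ and $j\ge1$, then $B_j\subset B(y,2r_j)$ and
$B(y,6r_j)\subset B_{j-1}$. Theorem~\ref{thm-Wolff}, applied to $U-m_{j-1}$,
gives
\begin{equation}\label{eq-BMO1}
   0\le U(y)-m_{j-1}\le Cd_j+CW^\nu(y,4r_j)\quad\text{for }y\in B_j.
\end{equation}
Applying Lemma~\ref{lem-MW} with $t=1$ to the restriction of $\nu$ to $5B_j$,
we also get
\begin{equation}\label{eq-BMO2}
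   \int_{B_j}W^\nu(y,4r_j)\,d\mu(y)\le C\mu(B_j).
\end{equation}

Let $N\ge1$ be an integer. Then $W^\nu(y,4r_j)\le W^\nu(y,4r_{j+N})+CN$.
Averaging \eqref{eq-BMO1} over $B_{j+N}$ and using \eqref{eq-BMO2} therefore
shows that
\begin{equation}\label{eq-BMO3}
   d_j+\dots+d_{j+N}=m_{j+N}-m_{j-1}\le C_1(d_j+N),
\end{equation}
with $C_1$ independent of $j$ and $N$.

Fix $N\ge2C_1$. By \eqref{eq-BMO3}, for each $j$ there is $i$ with
$j<i\le j+N$ and $d_i\le\frac12d_j+C_1$. Hence $d_j\le\max\{d_1,2C_1\}$ along a
sequence of indices which starts at $1$ and has gaps at most $N$. Another use of
\eqref{eq-BMO3} shows that $d_j\le C$ for all $j$. Now \eqref{eq-BMO1} and
\eqref{eq-BMO2} give $\osc_1(U,B_j)\le C$. The doubling property takes care of
the intermediate radii.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-BMO}]
Assume that \ref{b-n} holds. If small balls $B_i$ cover a compact subset of
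$E$, then $\max_i\zeta_{B_i}$ shows that its capacity is at most
$C\sum_ir_i^{-p}\mu(B_i)$. Thus $\Cpmu(E)=0$.

Suppose that $u\in\BMO(\Om,\mu)$ is \A-(super)harmonic in $\Om\setm E$ and has
no \A-(super)harmonic extension. By the John--Nirenberg inequality for doubling
measures (see \cite[Chapter~3]{BBbook}), $u\in L^p\loc(\Om)$ and
$\osc_p(u,2B)\le C$ for all sufficiently small balls that meet a given compact
subset of $\Om$. Theorem~\ref{thm-measure}, with $\gamma=p$, provides a measure
$\nu\ne0$ on $E$ such that $\nu(B)\le Cr^{-p}\mu(B)$ for all small balls. But
then $\nu(E)\le C\Hmu(E)=0$. This contradiction proves \ref{b-h} and \ref{b-s}.

Assume instead that $\Hmu(E)>0$. If $\Cpmu(E)>0$, then we extend the bounded
functions from Theorem~\ref{thm-bounded}\,\ref{bd-pos} by zero to $E$, and see
that \ref{b-h} and \ref{b-s} fail. Otherwise $\mu(E)=0$. Choose a compact set
$K\subset E$ with $\Hmu(K)>0$. The dyadic proof of Frostman's lemma
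\cite[Theorem~8.8]{Mattila} applies to the gauge $\ell(Q)^{-p}\mu(Q)$, since
$\mu$ is doubling. It gives a measure $\nu\ne0$ on $K$ with
$\nu(B)\le Cr^{-p}\mu(B)$ for all small balls. By Lemmas~\ref{lem-BMO}
and~\ref{lem-U}, the function $-U_\nu$ shows that \ref{b-h} and \ref{b-s} fail.
\end{proof}

\section{Equations with absorption;
Theorems~\ref{thm-abs} and~\ref{thm-good}}\label{sect-abs}

Solutions of \eqref{eq-abs} are not assumed to be integrable near $E$. The
factor $\Psi^{m-p}$ in Lemma~\ref{lem-flux} enables us to prove that they are.
As in \cite{BP}, we test with a high power of the cutoff function.

\begin{lem}\label{lem-abs}
Assume that $E$ is $q$-null and that $u$ is a solution of \eqref{eq-abs} in
$\Om\setm E$. Then $u$ is locally bounded in $\Om$.
\end{lem}

\begin{proof}
Since $-u$ is also a solution, it suffices to consider $v=u_+$. Testing with
$\theta\min\{v/\eps,1\}$ and letting $\eps\to0$ shows that
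\begin{equation}\label{eq-Kato}
   \int\A(\nabla v)\cdot\nabla\theta\,dx+\int v^q\theta\,d\mu\le0
\end{equation}
for all Lipschitz $\theta\ge0$ with compact support in $\Om\setm E$. In
particular, $v$ is an \A-subsolution. By Proposition~\ref{prop-Lq}, applied to
$1+v$, we only need to show that $v\in L^q\loc(\Om)$.

Let $D$ be a ball of radius $\rho$ with $\overline{3D}\subset\Om$. By
Lemma~\ref{lem-cover}, $E\cap\overline{2D}$ has a weighted cover with any
prescribed mesh $\delta\le\rho$ and with $\|\Lambda\|_{s'}\le1$. Let
\[
   p-1<\gamma<q,\qquad m=\frac{pq}{q-\gamma},\qquad
   I=\int v^q\Psi^m\,d\mu<\infty,
\]
and let $G=M(v^\gamma\Psi^{m-p})^{(p-1)/\gamma}$. As $(m-p)q/\gamma=m$, the
maximal theorem gives $\|G\|_s\le CI^{1/s}$.

We apply Lemma~\ref{lem-flux} to $v$, with $\lambda=0$. For every ball $B$ we
have $a(B)^{p-1}\le G$ on $2B$. Hence \eqref{eq-flux} yields
\[
   \Phi\le C\int\Lambda G\,d\mu\le CI^{1/s}.
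\]
By \eqref{eq-Kato} with $\theta=\Psi^m$ and \eqref{eq-flux2},
\[
   I\le\beta\int|\nabla v|^{p-1}|\nabla\Psi^m|\,d\mu
    \le C\Phi+\frac{C}{\rho^p}\int_{4D}G\,d\mu\le C_DI^{1/s},
\]
where $C_D$ does not depend on the cover. Thus $I\le C_D^{s'}$. Letting
$\delta\to0$ and using Fatou's lemma shows that $v\in L^q(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-abs}]
Assume first that $E$ is $q$-null, and let $u$ be a solution in $\Om\setm E$.
By Lemma~\ref{lem-abs}, $u$ is locally bounded in $\Om$. Let
$0\le\theta\in C_0^\infty(\Om)$. As $\Cpmu(E)=0$, there are Lipschitz functions
$0\le\eta_k\le1$, vanishing near $E\cap\supp\theta$, such that $\eta_k\to1$
a.e.\ and $\|\nabla\eta_k\|_p\to0$. Testing with $u\theta^p\eta_k^p$ and letting
$k\to\infty$ gives
\[
   \int_{\Om\setm E}|\nabla u|^p\theta^p\,d\mu\le C\int|u|^p|\nabla\theta|^p\,d\mu.
\]
Thus $u\in\Hp\loc(\Om)$, by \eqref{eq-Sob-rem}. Testing with $\theta\eta_k$ and
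letting $k\to\infty$ now shows that $u$ is a solution in $\Om$.

Conversely, let $\nu\ne0$ have compact support $K\subset E$ and satisfy
$W^\nu(\,\cdot\,,1)\in L^q$. By \eqref{eq-U}, $U:=U_\nu\in L^q(B_*)$. For large
$j$, let
\[
   G_j=\{x\in B_*:\dist(x,K)>1/j\}.
\]
Then $U$ is bounded and \A-harmonic in $G_j$, and $U\in\Hp(G_j)$. There is a
solution $u_j$ of \eqref{eq-abs} in $G_j$ with $U-u_j\in\Hp_0(G_j)$ and
$0\le u_j\le U$. Indeed, replace $|u|^{q-1}u$ by $\min\{u_+,\sup_{G_j}U\}^q$,
solve the resulting equation by the theory of monotone operators, and compare
the solution with $0$ and $U$.

Since $(u_{j+1}-u_j)_+\le U-u_j$, the left-hand side belongs to $\Hp_0(G_j)$.
Using it as a test function shows that $u_{j+1}\le u_j$ in $G_j$. Let
$u=\lim_{j\to\infty}u_j$. By the Caccioppoli inequality, $u_j\to u$ weakly in
$\Hp\loc(B_*\setm K)$. For $0\le\theta\in C_0^\infty(B_*\setm K)$, testing with
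$\theta(u_j-u)$ then gives
\[
   \int\theta(\A(\nabla u_j)-\A(\nabla u))\cdot\nabla(u_j-u)\,dx\to0.
\]
By \cite[Lemma~3.73]{HKM}, $\A(\nabla u_j)\to\A(\nabla u)$ weakly, locally in
$B_*\setm K$. Hence $u$ is a solution of \eqref{eq-abs} in
$B_*\setm K\supset\Om\setm E$.

It remains to see that $u$ is not a solution in $\Om$. Choose
$\eta\in C_0^\infty(\Om)$ with $0\le\eta\le1$ and $\eta=1$ near $K$. Let $j$ be
so large that $\supp\nabla\eta\subset G_j$. Subtract the equations for $U$ and
$u_j$ in $G_j$, and test with $\eta\min\{(U-u_j)/\eps,1\}$. The term in which the
gradient falls on the second factor is nonnegative, by monotonicity. We drop it
and let $\eps\to0$. As $\nabla U=\nabla u_j$ a.e.\ where $U=u_j$, we obtain
\[
   \nu(K)=\int\A(\nabla U)\cdot\nabla\eta\,dx
   \le\int\A(\nabla u_j)\cdot\nabla\eta\,dx+\int_{G_j}u_j^q\eta\,d\mu.
\]
Since $u_j\le U\in L^q(B_*)$, we may let $j\to\infty$ and get
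\[
   \int\A(\nabla u)\cdot\nabla\eta\,dx+\int u^q\eta\,d\mu\ge\nu(K)>0.
\]
So $u$ is not a solution in $\Om$. The last statement of the theorem follows
from \eqref{eq-Bessel}.
\end{proof}

We finally turn to measure data on unweighted $\R^n$, with
$\A(x,\xi)=|\xi|^{p-2}\xi$. A \emph{renormalized solution} of the problem in
Theorem~\ref{thm-good} is a function $u\in L^q(\Om)$ which is a renormalized
solution of
\[
   -\Delta_pu=\sigma:=\nu-|u|^{q-1}u\,dx
\]
in the sense of Dal Maso--Murat--Orsina--Prignet~\cite{DMOP}. We only use the
following parts of their definition. The truncations of $u$ belong to
$\Hp_0(\Om)$, and $|\nabla u|^{p-1}\in L^1(\Om)$. Moreover,
\begin{equation}\label{eq-renorm}
   \int\A(\nabla u)\cdot\nabla(H(u)\theta)\,dx
   =\int H(u)\theta\,d\sigma_0+H(\infty)\int\theta\,d\sigma_{\rm s}^+
     -H(-\infty)\int\theta\,d\sigma_{\rm s}^-
\end{equation}
whenever $\theta$ is Lipschitz with compact support in $\Om$ and $H$ is
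Lipschitz with $H'$ compactly supported. Here
$\sigma=\sigma_0+\sigma_{\rm s}^+-\sigma_{\rm s}^-$ is the decomposition of
$\sigma$ into its absolutely continuous and singular parts with respect to the
$p$-capacity.

\begin{proof}[Proof of Theorem~\ref{thm-good}]
The existence of a solution under the capacity condition is proved in
\cite{BNV}. Conversely, let $u$ be a renormalized solution. Then
\eqref{eq-hyp} holds with $\lambda=|\sigma|$. To see this, apply
\eqref{eq-renorm} to $t\mapsto H(\max\{-k,\min\{t,k\}\})$ and let $k\to\infty$.

Let $D$ be a ball with $\overline{3D}\subset\Om$, and let $K\subset D$ be a
compact set with $B_{p,s'}(K)=0$. By the Hahn decomposition and inner
regularity, it suffices to show that $\nu(K)=0$ for all such $K$.

By \eqref{eq-Bessel} and Lemma~\ref{lem-cover}, $K$ has Lebesgue measure zero,
and it has weighted covers with meshes tending to $0$ and with
$\|\Lambda_k\|_{s'}\to0$. Fix $p-1<\gamma<q$ and $m=2p$, and let
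\[
   G=M(|u|^\gamma\chi_\Om)^{(p-1)/\gamma}\in L^s.
\]
Lemma~\ref{lem-flux}, with $E=K$, gives
\[
   \Phi_k\le C\int\Lambda_kG\,dx+C\int\phi_k\Psi_k^m\,d|\sigma|.
\]
The first integral tends to $0$ by H\"older's inequality. In the second one, the
integrand is at most $1$, vanishes on $K$, and is eventually zero at each point
outside $K$. Hence $\Phi_k\to0$, by dominated convergence.

The functions $\theta_k=1-\psi_k^m$ are supported in $D$ for large $k$, and
converge boundedly to $\chi_K$. By \eqref{eq-renorm} with $H\equiv1$,
\[
   |\nu(K)|=|\sigma(K)|
   =\lim_{k\to\infty}\biggl|\int\A(\nabla u)\cdot\nabla\theta_k\,dx\biggr|
   \le\lim_{k\to\infty}m\Phi_k=0.\qedhere
\]
\end{proof}

\end{document}
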